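\documentclass[a4paper,12pt]{amsart}

\usepackage[margin=2cm]{geometry}
\usepackage{amssymb, amsmath, mathtools}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\numberwithin{equation}{section}

\newcommand{\Kk}{\mathcal{K}}
\newcommand{\Bb}{\mathcal{B}}
\newcommand{\Mm}{\mathcal{M}}
\newcommand{\Qq}{\mathcal{Q}}
\newcommand{\Rr}{\mathcal{R}}
\newcommand{\Ff}{\mathcal{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\dist}{\operatorname{dist}}

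\begin{document}

\title[Stably finite extensions, AF embeddings and the UCT]{Stably finite extensions, AF embeddings and the universal coefficient theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Blackadar and Kirchberg asked whether, for separable nuclear $C^*$-algebras, stable finiteness implies quasidiagonality and quasidiagonality implies AF-embeddability. We prove that both answers are positive if and only if every separable nuclear $C^*$-algebra satisfies the universal coefficient theorem for two coefficient algebras: a countable direct sum of universal UHF algebras, and the hyperfinite $\mathrm{II}_1$ factor. We also prove that positive answers to both questions within the UCT class imply positive answers in general. We deduce some concrete $K$-theoretic consequences of a positive solution.
\end{abstract}

\maketitle

\section{Introduction}

This paper identifies the part of the universal coefficient theorem (UCT) that is equivalent to AF-embeddability of all separable, nuclear, stably finite $C^*$-algebras.

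Subalgebras of AF algebras are quasidiagonal, and quasidiagonal $C^*$-algebras are stably finite. Blackadar and Kirchberg \cite[Section~7.3]{BK} asked whether these two implications can be reversed for separable nuclear $C^*$-algebras; see also \cite[Problems VII and~VIII]{STW} and the survey \cite{SchSurvey}. Positive answers to both questions amount to the following statement:
\begin{gather}\label{E}\tag{E}
\text{every separable, nuclear, stably finite $C^*$-algebra embeds in an AF algebra.}
\end{gather}

The strongest general results concern two extreme cases. A separable nuclear $C^*$-algebra that has a faithful trace and satisfies the UCT is quasidiagonal by work of Tikuisis, White and Winter \cite{TWW}, and is AF-embeddable by work of Schafhauser \cite{Sch}. Lin has recently announced that the UCT can be removed from the first of these theorems for simple unital algebras \cite{Lin26}; we do not use this. At the other extreme, Ozawa showed that cones over separable exact $C^*$-algebras are AF-embeddable \cite{Oz}, and Gabe settled the problem for all traceless ones \cite{GabeAF}.

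Many natural examples fall between these extremes. An Huef, Ng and Sims \cite{aHNS}, continuing the analysis of higher-rank graphs in \cite{CaHS}, describe a $2$-graph whose $C^*$-algebra is stably finite, has no faithful trace, and has an infinite quotient. They study such algebras through their extensions, using Spielberg's $K$-theoretic test for stable finiteness \cite{Spi}. Spielberg, Brown and Dadarlat \cite{BD}, and Moutzouris \cite{Mou} have given conditions under which AF-embeddability or quasidiagonality passes across one stably finite extension. Here too the UCT is a hypothesis, this time on the quotient.

Statement~\eqref{E} makes no mention of $KK$-theory, so one might hope that the UCT is only an artefact of the known proofs (see \cite{Win} for a discussion). We show that it is not. Let $\Qq$ be the universal UHF algebra and $\Rr$ the hyperfinite $\mathrm{II}_1$ factor, and consider the statement
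\begin{gather}\label{U}\tag{U}
\begin{gathered}
KK(A,D) \to \Hom(K_0(A),K_0(D)) \text{ is bijective for every separable nuclear $A$,}\\
\text{both when $D = c_0 \otimes \Qq$ and when $D = \Rr$.}
\end{gathered}
\end{gather}
This is the UCT of \cite{RS} for one coefficient algebra with rational $K$-theory and one with real $K$-theory. Our main theorem, Theorem~\ref{thm:main}, says that \emph{\eqref{E} and~\eqref{U} are equivalent, and both are equivalent to the restriction of~\eqref{E} to $C^*$-algebras that satisfy the UCT}. So a proof of~\eqref{E} just for the UCT class would already establish~\eqref{U} for all separable nuclear $C^*$-algebras. In the other direction, a single nuclear $C^*$-algebra violating~\eqref{U} would yield a negative answer to one of Blackadar and Kirchberg's questions inside the UCT class. We do not decide whether \eqref{E} and~\eqref{U} are true, and we do not know whether the question about quasidiagonality is equivalent to them on its own.

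There are two difficulties. The first arises in deducing~\eqref{U} from~\eqref{E}. A class in $KK(A,\Rr)$ need not visibly involve any nuclear subalgebra of $\Rr$, so there seems to be nothing to which~\eqref{E} applies. We get around this by showing that $\Rr$ can be replaced by the multiplier algebra of a hereditary subalgebra of $\Qq$. The corresponding corona algebra is purely infinite, so Kirchberg's theorems convert $KK$-classes into nuclear extensions with a faithful trace. Extensions of this kind were studied by Lin and Ng \cite{LinNg}.

The second difficulty arises in the converse. A stably finite $C^*$-algebra is assembled from pieces with faithful traces along a chain of ideals that may be far from well ordered, so one cannot apply Spielberg's method one extension at a time. Instead we fix a finite set and a tolerance, and move along the chain in such a way that the error after each step is the maximum, not the sum, of the errors so far. This is in the spirit of Voiculescu's and Ozawa's proofs of homotopy invariance \cite{Voi, Oz}. The way we use the UCT to produce small perturbations is related to Dadarlat's work on the topology of the Kasparov groups \cite{Dad}.

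\smallskip

Section~\ref{sec:prelims} fixes notation and states the results that we quote. In Section~\ref{sec:R} we study $KK(A,\Rr)$ for nuclear $A$, and show that~\eqref{U} removes the UCT from Schafhauser's theorem. In Section~\ref{sec:UtoE} we prove, in three steps, that \eqref{U} implies~\eqref{E}. In Section~\ref{sec:ext} we construct three stably finite extensions. Two of them show that \eqref{E} implies~\eqref{U}. The third reduces~\eqref{E} to $KK$-contractible algebras, and does the same for the AF-embedding problem for exact $C^*$-algebras (Corollary~\ref{cor:exact}). That section ends with two consequences of~\eqref{E} that involve only $K$-theory (Corollary~\ref{cor:Ktheory}). Section~\ref{sec:examples} contains two examples.

\section{Preliminaries}\label{sec:prelims}

We write $\tilde A$ for the $C^*$-algebra obtained by adjoining a new unit to $A$, whether or not $A$ has one, and we put $SA = C_0(0,1) \otimes A$ and $CA = C_0(0,1] \otimes A$. Tensor products are minimal. A \emph{projection over $A$} is a projection in some $M_n(A)$. A \emph{trace} is a tracial state unless we call it densely defined, and $\tr$ denotes the trace on an algebra that has only one. We write $\precsim$ and $\sim$ for Cuntz subequivalence and equivalence. We regard maps defined on a quotient of $A$ as maps on $A$ without comment.

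\subsection{Stable finiteness and extensions}

We call $A$ \emph{stably finite} if no $M_n(\tilde A)$ contains a proper isometry. Part~(2) of the next lemma is a form of Spielberg's test \cite[Lemma~1.5]{Spi}.

\begin{lemma}\label{lem:sf}
\begin{enumerate}
\item A $C^*$-algebra $A$ is stably finite if and only if every nonzero projection over $A$ has nonzero class in $K_0(A)$. In that case these classes have infinite order.
\item Let $I$ be an ideal of $E$ with $E/I$ stably finite. If every nonzero projection over $I$ has nonzero class in $K_0(E)$, then $E$ is stably finite.
\end{enumerate}
\end{lemma}
\begin{proof}
If $v \in M_n(\tilde A)$ is a proper isometry, then $1 - vv^*$ is a nonzero projection over $A$ of class zero. If $p \neq 0$ and $[p] = 0$, then $p \oplus 1_n$ is equivalent to $0 \oplus 1_n$ for some $n$, so $A$ is not stably finite. Considering $p \oplus \dots \oplus p$ completes~(1). For~(2), a projection over $E$ of class zero vanishes in $E/I$ by~(1), and so is a projection over $I$.
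\end{proof}

In particular, suspensions are stably finite, and stable finiteness passes to split extensions and to direct limits.

\subsection{\texorpdfstring{$KK$}{KK}-theory and universal coefficients}

Our general reference is \cite{Bl}. For separable $A$ and arbitrary $D$, we define $KK(A,D)$ as the direct limit of the groups $KK(A,D_0)$ over separable subalgebras $D_0$ of $D$. This is Kasparov's group when $D$ is $\sigma$-unital; see \cite[Appendix~B]{CGSTW}. The functor $KK(A,\cdot)$ is homotopy invariant, it sends inclusions of full corners to isomorphisms, and it sends conjugation by an isometry in the multiplier algebra to the identity. When $A$ is nuclear, it associates a six-term exact sequence to every extension.

Homomorphisms $\phi,\psi : A \to E$ that agree modulo an ideal $J$ determine a class $[\phi,\psi] \in KK(A,J)$. These classes are natural, additive and homotopy invariant. They satisfy $[\phi,\psi] + [\psi,\chi] = [\phi,\chi]$, and $[\Ad u \circ \phi, \phi] = 0$ for unitaries $u \in 1 + J$.

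\begin{lemma}\label{lem:realise}
Let $A$ and $A'$ be separable and nuclear, and let $\alpha \in KK(A,A')$. There are an extension $0 \to A \otimes \Kk \to E \to C \to 0$ in which $C$ is the suspension of a separable nuclear $C^*$-algebra, and a $KK$-equivalence from $E$ to $A'$ whose restriction to $A$ is $\alpha$.
\end{lemma}
\begin{proof}
The Kasparov category is triangulated, and semisplit extensions give exact triangles \cite{MN}. Representing $\alpha$ by an extension of $A$ by $SA' \otimes \Kk$, we see that the cone of $\alpha$ can be taken to be a separable nuclear algebra $C$. By Bott periodicity we can take $C$ to be a suspension. The connecting morphism in $KK^1(C,A)$ is the class of an extension $E$ of $C$ by $A \otimes \Kk$. The triangles of this extension and of $\alpha$ share a morphism, so they are isomorphic by an isomorphism that fixes $A$ and $C$.
\end{proof}

We call $N$ \emph{acyclic} if it is separable and nuclear and $K_*(N) = 0$. We call $D$ a \emph{UCT coefficient algebra} if $KK(N,D) = 0$ for every acyclic $N$. If two terms of an extension are UCT coefficient algebras, then so is the third. A \emph{rational UCT algebra} is a separable nuclear $C^*$-algebra that satisfies the UCT and whose $K$-groups are rational vector spaces. Countable direct sums of rational UCT algebras are rational UCT algebras.

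\begin{lemma}\label{lem:coeff}
\begin{enumerate}
\item Suppose that $K_*(D)$ is divisible. Then $D$ is a UCT coefficient algebra if and only if $KK(A,D) \to \Hom(K_*(A),K_*(D))$ is bijective for every separable nuclear $A$.
\item If $c_0 \otimes \Qq$ is a UCT coefficient algebra, then so is every rational UCT algebra.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Given $A$, there are a separable commutative $A'$ and a class in $KK(A',A)$ that induces an isomorphism in $K$-theory. Its cone is acyclic. So if $D$ is a UCT coefficient algebra, then $KK(A,D) \cong KK(A',D)$, and the UCT for $A'$ gives bijectivity. The converse is clear.

(2) Every rational UCT algebra is a retract in $KK$ of $(c_0 \otimes \Qq) \oplus S(c_0 \otimes \Qq)$.
\end{proof}

So \eqref{U} says precisely that $c_0 \otimes \Qq$ and $\Rr$ are UCT coefficient algebras.

\subsection{Ample representations}

A representation $\pi$ of a separable $C^*$-algebra $A$ on a separable Hilbert space $H$ is \emph{ample} if its unital extension to $\tilde A$ is faithful and has no nonzero compact operator in its range. The direct sum of an ample representation with any representation on a separable space is ample. By Voiculescu's theorem \cite[Section~1.7]{BO}, any two ample representations are approximately unitarily equivalent, and unitarily equivalent modulo the compact operators. We write $\pi^\infty$ for the countable multiple of $\pi$, and we also write $\pi$ for $1 \otimes \pi : A \to \Mm(D \otimes \Kk(H))$.

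Kasparov proved that $1 \otimes \pi$ is absorbing when $A$ is nuclear \cite{Kas}. We use this through the following consequences; see \cite{Tho} for (1) and~(2), and \cite[Section~3]{DE} for~(3).

\begin{theorem}\label{thm:absorb}
Let $A$ be separable and nuclear, let $D$ be separable, and let $\pi$ be an ample representation of $A$.
\begin{enumerate}
\item Every element of $KK(A,D)$ is $[\phi,\pi]$ for some $\phi : A \to \Mm(D \otimes \Kk)$ that agrees with $\pi$ modulo $D \otimes \Kk$.
\item If $\theta : A \to \Mm(D \otimes \Kk)/(D \otimes \Kk)$ has class zero in $KK^1(A,D)$, then a unitary multiplier conjugates $\theta \oplus \pi$ to $\pi$ modulo $D \otimes \Kk$.
\item If $\phi,\psi : A \to \Mm(D \otimes \Kk)$ agree modulo $D \otimes \Kk$ and $[\phi,\psi] = 0$, then $\phi \oplus \pi^\infty$ and $\psi \oplus \pi^\infty$ are approximately unitarily equivalent by unitaries in $1 + D \otimes \Kk$.
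\end{enumerate}
\end{theorem}

\subsection{Two embedding theorems}

For a countable rational subspace $G$ of $\R$ containing $1$, let $\Qq_G$ be the simple unital AF algebra with ordered $K_0$-group $G$ and $[1] = 1$. It has a unique trace, which induces the inclusion $G \subseteq \R$. We have $\Qq_\Q = \Qq$.

\begin{theorem}[{Schafhauser \cite[Theorem~D]{Sch}}]\label{thm:sch}
Let $A$ be a unital separable nuclear $C^*$-algebra that satisfies the UCT, let $\tau$ be a faithful trace on $A$, and let $G$ be the rational span of $\tau_*(K_0(A))$. Then there is a unital trace-preserving embedding of $A$ in $\Qq_G$.
\end{theorem}

\begin{theorem}[{Kirchberg; see \cite[Chapter~8]{Ror} and \cite{GabeClass}}]\label{thm:kirch}
Let $A$ be separable and nuclear, and let $D$ be unital, simple and purely infinite. Every $x \in KK(A,D)$ is the class of an embedding of $A$ in $D$. If $A$ is unital and $x_*[1] = [1]$, then the embedding can be chosen to be unital. Two unital embeddings with the same class are asymptotically unitarily equivalent.
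\end{theorem}

\section{\texorpdfstring{$KK$}{KK}-theory with coefficients in the hyperfinite factor}\label{sec:R}

Let $B$ be a nonunital hereditary subalgebra of $\Qq$ on which $\tr$ has norm one. Any such subalgebra is AF with dimension range $[0,1) \cap \Q$, so $B$ is unique up to isomorphism. It has a unique trace and is weakly dense in $\Rr$. We identify
\[
M \coloneqq \Mm(B)
\]
with the idealiser of $B$ in $\Rr$, and write $q : M \to M/B$ for the quotient map. We need two known facts. The algebra $M/B$ is simple and purely infinite \cite{Ell, Lin04}, and exactly one ideal of $\Mm(B \otimes \Kk)$ lies strictly between $B \otimes \Kk$ and $\Mm(B \otimes \Kk)$ \cite{Ell}.

\subsection{Summing classes of small trace}

Let $\Ff(\Rr)$ be the closed ideal of $\Rr \mathbin{\bar\otimes} \Bb(\ell^2)$ generated by the finite projections, and let $\Ff(M) = \Ff(\Rr) \cap \Mm(B \otimes \Kk)$. The projection $1 \otimes e_{11}$ is full in $\Ff(\Rr)$. It is also full in $\Ff(M)$, by the second fact above. The corresponding corners are $\Rr$ and $M$.

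For $P \in \{M,\Rr\}$ and $k \in \{1,2\}$, let $L_k(P) = \ell^\infty(\N^k,P)$. Let $J_k(P)$ be the ideal of those $f \in L_k(P)$ such that $\|f(n)\|_2 \to 0$ as the smallest coordinate of $n$ tends to infinity. We have evaluations $\ev_n : L_1(P) \to P$, and homomorphisms $p_1,p_2 : L_1(P) \to L_2(P)$ given by
\[
(p_1 f)(m,n) = f(m) \quad\text{ and }\quad (p_2 f)(m,n) = f(n).
\]
Both carry $J_1(P)$ into $J_2(P)$.

Let $Y = \{f \in C\Rr : f(1) \in M\}$ be the mapping cone of $M \subseteq \Rr$. We define $L_k(Y)$, $J_k(Y)$ and $\Ff(Y)$ to be the mapping cones of $L_k(M) \subseteq L_k(\Rr)$, of $J_k(M) \subseteq J_k(\Rr)$ and of $\Ff(M) \subseteq \Ff(\Rr)$. The maps above act on these pointwise.

\begin{lemma}\label{lem:sum}
Let $A$ be separable and nuclear, and let $P$ be $\Rr$ or $Y$. Suppose that $z \in KK(A,J_1(P))$ satisfies $(p_1)_*z = (p_2)_*z$ in $KK(A,J_2(P))$. Then $(\ev_n)_*z = 0$ in $KK(A,P)$ for some $n$.
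\end{lemma}
\begin{proof}
Choose separable subalgebras $J' \subseteq J_1(P)$ and $J'' \subseteq J_2(P)$ with $p_1(J'), p_2(J') \subseteq J''$, and a representative $z' \in KK(A,J')$ of $z$ such that $(p_1)_*z' = (p_2)_*z'$ in $KK(A,J'')$. The elements of $J''$, or their values if $P = Y$, generate a separable subalgebra of $J_2(\Rr)$. Let $g$ be a strictly positive element of this subalgebra. Choose $n_1 < n_2 < \cdots$ such that $\tr(g(m,n)) < 2^{-j}$ whenever $m,n \ge n_j$, and define a homomorphism
\[
\Sigma : L_2(\Rr) \to \Rr \mathbin{\bar\otimes} \Bb(\ell^2), \qquad \Sigma(f) = \sum_{j \ge 1} f(n_j,n_{j+1}) \otimes e_{jj}.
\]
It carries $L_2(M)$ into $\Mm(B \otimes \Kk)$. Since $\Sigma(g)$ has finite trace, it belongs to $\Ff(\Rr)$. Hence $\Sigma$ induces a homomorphism $J'' \to \Ff(P)$.

Let $s$ be the unilateral shift. For $f \in J'$ we have an orthogonal sum
\[
\Sigma(p_1 f) = \ev_{n_1}(f) \otimes e_{11} + (1 \otimes s)\,\Sigma(p_2 f)\,(1 \otimes s)^*.
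\]
Applying both sides to $z'$ and cancelling, we find that $(\ev_{n_1})_*z$ has image zero in $KK(A,\Ff(P))$. The corner inclusion $P \to \Ff(P)$ induces an isomorphism on $KK(A,\cdot)$: for $M$ and $\Rr$ because the corner is full, and then for $Y$ by the five lemma. So $(\ev_{n_1})_*z = 0$.
\end{proof}

Part~(2) of the next result is a $KK$-theoretic counterpart of the uniqueness theorem that Hua and White prove under the UCT \cite{HW}.

\begin{proposition}\label{prop:R}
Let $A$ be separable and nuclear.
\begin{enumerate}
\item The inclusion $M \subseteq \Rr$ induces an isomorphism $KK(A,M) \cong KK(A,\Rr)$.
\item If $A$ is unital and $\phi,\psi : A \to \Rr$ are unital homomorphisms with $\tr \circ\, \phi = \tr \circ\, \psi$, then $[\phi] = [\psi]$ in $KK(A,\Rr)$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) It suffices to show that $KK(A,Y) = 0$ for every separable nuclear $A$. Kaplansky's density theorem gives $L_k(M)/J_k(M) = L_k(\Rr)/J_k(\Rr)$. So $L_k(Y)/J_k(Y)$ is the mapping cone of an identity map, and is contractible. Hence $KK(A,J_k(Y)) \to KK(A,L_k(Y))$ is bijective for $k = 1,2$.

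Let $c : Y \to L_1(Y)$ be the inclusion of the constant sequences. Given $x \in KK(A,Y)$, let $z \in KK(A,J_1(Y))$ be the preimage of $c_*x$. Since $p_1 \circ c = p_2 \circ c$, we have $(p_1)_*z = (p_2)_*z$. Also $(\ev_n)_*z = x$ for every $n$, so $x = 0$ by Lemma~\ref{lem:sum}.

(2) By \cite[Proposition~1.1]{Sch} there are unitaries $u_n \in \Rr$ with $\|u_n\phi(a)u_n^* - \psi(a)\|_2 \to 0$ for all $a$. So $\Phi = (\Ad u_n \circ \phi)_n$ agrees with the constant sequence $\psi$ modulo $J_1(\Rr)$. Put $z = [\Phi,\psi]$. Then $(\ev_n)_*z = [\phi] - [\psi]$ for every $n$, and
\[
(p_1)_*z - (p_2)_*z = [\Ad w \circ p_2\Phi,\ p_2\Phi], \qquad\text{ where } w(m,n) = u_m u_n^*.
\]
By Lemma~\ref{lem:sum} it suffices to show that this class vanishes.

The unitary $w$ commutes modulo $J_2(\Rr)$ with $\psi(A)$, and hence with $\psi(A)''$. As $A$ is nuclear, $\psi(A)''$ is generated by an increasing sequence of unital finite-dimensional subalgebras $F_k$. Averaging over the unitary group of $F_k$ gives an expectation $E_k$ onto $F_k' \cap \Rr$, and $\|w(m,n) - E_k(w(m,n))\|_2 \to 0$ for each $k$. This remains true if $k = k(m,n)$ tends to infinity slowly enough. The polar decomposition of $E_k(w(m,n))$ in the finite von Neumann algebra $F_k' \cap \Rr$ can be taken to have a unitary part. Write this unitary as $e^{ih(m,n)}$, with $h(m,n) \in F_k' \cap \Rr$ self-adjoint of norm at most $\pi$. Then $h$ commutes with $\psi(A)$ modulo $J_2(\Rr)$, and $e^{-ih}w \in 1 + J_2(\Rr)$. The path $e^{-ith}w$, $t \in [0,1]$, now gives
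\[
[\Ad w \circ p_2\Phi,\ p_2\Phi] = [\Ad (e^{-ih}w) \circ p_2\Phi,\ p_2\Phi] = 0. \qedhere
\]
\end{proof}

\subsection{Enlarging a \texorpdfstring{$C^*$}{C*}-algebra with a faithful trace}

The advantage of $M$ over $\Rr$ is that its nuclear subalgebras can be enlarged by working in $M/B$.

\begin{proposition}\label{prop:enlarge}
Let $A \subseteq C$ be a unital inclusion of separable nuclear $C^*$-algebras such that $KK(C,M/B) \to KK(A,M/B)$ is surjective, and let $\tau$ be a faithful trace on $A$. Then there are a $C^*$-algebra $E$ with $B + \C 1 \subseteq E \subseteq M$ and $E/B \cong C$, and a unital embedding $\phi : A \to E$ with $\tr \circ\, \phi = \tau$.
\end{proposition}
\begin{proof}
Lebesgue measure and $\tau$ determine a faithful trace on $\widetilde{CA}$ that has norm one on $CA$. Since $CA$ is contractible, Theorem~\ref{thm:sch} gives a trace-preserving embedding $CA \subseteq \Qq$. Let $h \in CA$ be the function $t \mapsto t1_A$. Its spectrum is $[0,1]$, so $\overline{h\Qq h}$ is nonunital and we may identify it with $B$. The inclusion $CA \subseteq B$ is nondegenerate, and so extends to an inclusion $\Mm(CA) \subseteq M$. Let $\phi(a) = 1 \otimes a \in \Mm(CA)$. Then $\tr(\phi(a)) = \lim_n \tr(\phi(a)h^{1/n}) = \tau(a)$. Since $\|\phi(a)(1 - h^{1/n})\| = \|a\|$ for all $n$, the map $q \circ \phi$ is injective.

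By hypothesis and Theorem~\ref{thm:kirch}, there are a unital embedding $\beta : C \to M/B$ and a continuous path of unitaries $(u_t)_{t \ge 0}$ such that $u_t\beta(a)u_t^* \to q(\phi(a))$ for $a \in A$. Conjugating $\beta$, we may assume that $u_0 = 1$. We replace the path by a single unitary, using a standard patching argument (compare \cite{PW}).

Lift $(u_t)$ to a path of unitaries in $M$, and sample it at times tending slowly to infinity to get unitaries $U_n$ with $\|U_{n+1} - U_n\| \to 0$. Let $(a_k)$ be dense in $A$, let $x_k \in M$ lift $\beta(a_k)$, and put $y_k = \phi(a_k)$. Choose a quasicentral approximate identity $0 = e_0, e_1, \dots$ for $B$ with $e_{n+1}e_n = e_n$, and put $f_n = (e_n - e_{n-1})^{1/2}$. Then $\sum_n f_n^2 = 1$ strictly, and $f_mf_n = 0$ for $|m - n| > 1$. Passing to a subsequence of the $e_n$, we can arrange that $f_n$ commutes to within $2^{-n}$ with $x_k$, $y_k$ and $U_k$ for $k \le n+1$, and that $\|f_n(U_nx_k - y_kU_n)\| \to 0$ for each $k$. The strict sum $V = \sum_n f_nU_nf_n$ then satisfies, modulo $B$,
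\[
V^*V \equiv VV^* \equiv \sum_{|m-n| \le 1} f_m^2f_n^2 = 1
\quad\text{ and }\quad
Vx_k - y_kV \equiv \sum_n f_n(U_nx_k - y_kU_n)f_n \equiv 0.
\]
So $\Ad q(V) \circ \beta$ extends $q \circ \phi$. Take $E$ to be the preimage of its range under $q$.
\end{proof}

We apply this twice, with different choices of $C$.

\begin{corollary}\label{cor:unique}
Let $A$ be a unital separable nuclear $C^*$-algebra with a faithful trace $\tau$. Then $A$ embeds unitally in a separable nuclear $C^*$-algebra that has exactly one trace, and this trace is faithful and extends $\tau$.
\end{corollary}
\begin{proof}
The inclusion $A \subseteq A \otimes \mathcal{O}_\infty$ is a $KK$-equivalence, so Proposition~\ref{prop:enlarge} applies to it. Let $\sigma$ be a trace on the resulting algebra $E$. Then $\sigma|_B = c\tr$ for some $c \ge 0$, and $\sigma - c\tr$ is a positive tracial functional on $E$ that vanishes on $B$. It is zero because $E/B$ has no trace. So $\sigma = \tr$, which is faithful.
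\end{proof}

\begin{corollary}\label{cor:tracial}
Assume~\eqref{U}. Then every unital separable nuclear $C^*$-algebra with a faithful trace has a trace-preserving embedding in some $\Qq_G$.
\end{corollary}
\begin{proof}
Call the algebra $A$. Tensoring with $\Qq$, we may assume that its $K$-groups are rational vector spaces. Let $C$ be a unital Kirchberg algebra satisfying the UCT with the same $K$-groups and unit class as $A$ \cite[Chapter~4]{Ror}. By Lemma~\ref{lem:coeff} and Theorem~\ref{thm:kirch}, there is a unital embedding $A \subseteq C$ that induces an isomorphism in $K$-theory. Its cone is acyclic. Now $B$ is a UCT coefficient algebra by Lemma~\ref{lem:coeff}, and $M$ is one by Proposition~\ref{prop:R}(1). So $M/B$ is one as well, and hence $KK(C,M/B) \cong KK(A,M/B)$. The algebra $E$ of Proposition~\ref{prop:enlarge} satisfies the UCT because $B$ and $C$ do, so Theorem~\ref{thm:sch} applies to it.
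\end{proof}

\section{From universal coefficients to AF embeddings}\label{sec:UtoE}

This section is devoted to the following half of our main theorem.

\begin{theorem}\label{thm:UtoE}
Statement~\eqref{U} implies statement~\eqref{E}.
\end{theorem}

Fix a separable, nuclear, stably finite $C^*$-algebra $A$, a finite set $F \subseteq A$, and $\eps > 0$. We call an ideal $I$ of $A$ \emph{good} if there are a separable, nuclear, stably finite $C^*$-algebra $D$, a homomorphism $\psi : A \to D$ with kernel $I$, and an AF subalgebra $C \subseteq D$ such that
\[
\dist(\psi(a),C) < \eps \qquad\text{ for all } a \in F.
\]
The ideal $A$ is good, and our aim is to show that $0$ is good. We descend along a maximal chain of ideals with stably finite quotients. Step~1 deals with gaps in the chain, Step~2 deals with its limit points, and Step~3 combines the two. The first two steps rest on the next lemma, whose point is that $\eps$ does not increase.

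\begin{lemma}\label{lem:transfer}
Let $I \subseteq J$ be ideals of $A$ with $J$ good. Let $D_0$ be separable, nuclear and stably finite, and let $\pi$ be an ample representation of $A/J$ on $H$. Let $\phi : A \to \Mm(D_0 \otimes \Kk(H))$ be a homomorphism such that $J \cap \ker\phi = I$ and
\[
k(a) \coloneqq \phi(a) - \pi(a) \in D_0 \otimes \Kk(H) \qquad\text{ for all } a \in A.
\]
If $D_0$ is AF, or if $\|k(a)\| < \eps$ for all $a \in F$, then $I$ is good.
\end{lemma}
\begin{proof}
The formula $\phi'(a) = k(a) + 1 \otimes \pi(a)$ defines a homomorphism $A \to \tilde D_0 \otimes \Bb(H)$ with kernel $I$. Let $\psi : A \to D$ and $C \subseteq D$ witness that $J$ is good, and let $\rho$ be an ample representation of $D$. Then $\rho \circ \psi$ is an ample representation of $A/J$. So we may assume that $\rho$ acts on $H$ and that $\rho \circ \psi - \pi$ takes values in $\Kk = \Kk(H)$. Put $C_0 = \tilde D_0$ and $k' = 0$ if $D_0$ is AF, and put $C_0 = \C 1$ and $k' = k$ otherwise. Define
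\[
D' = \tilde D_0 \otimes \Kk + 1 \otimes \rho(D) \quad\text{ and }\quad C' = C_0 \otimes \Kk + 1 \otimes \rho(C).
\]
Then $D'$ contains $\phi'(A)$. It is a split extension of $D$ by $\tilde D_0 \otimes \Kk$, so it is separable, nuclear and stably finite. The subalgebra $C'$ is an extension of one AF algebra by another, so it is AF.

Given $a \in F$, choose $c \in C$ such that $T = \rho(\psi(a) - c)$ has norm less than $\eps$. For each finite-rank projection $P$ on $H$,
\[
\phi'(a) \in k'(a) + 1 \otimes (1-P)T(1-P) + C'.
\]
As $P$ increases to $1$, we have $(1 \otimes P)k'(a)(1 \otimes P) \to k'(a)$ in norm. Therefore $\dist(\phi'(a),C') \le \max\{\|k'(a)\|,\|T\|\} < \eps$.
\end{proof}

\subsection{Step 1}

A densely defined lower semicontinuous trace $\tau$ on $J$ induces a homomorphism $\tau_* : K_0(J) \to \R$, natural for trace-preserving homomorphisms. It satisfies $\tau_*([p] - [p']) = \tau(p - p')$ when $p,p'$ are projections over $\tilde J$ whose difference has entries in the Pedersen ideal of $J$ \cite{Con}. The next result does not use~\eqref{U}.

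\begin{proposition}\label{prop:gaptrace}
Let $E$ be a separable, nuclear, stably finite $C^*$-algebra. Suppose that $J$ is minimal among the nonzero ideals of $E$ with stably finite quotient. Then $J$ has a faithful, densely defined, lower semicontinuous trace $\tau$ such that $\tau_*$ vanishes on the range of the index map $\partial : K_1(E/J) \to K_0(J)$.
\end{proposition}
\begin{proof}
For positive matrices $a,b$ over $\tilde E$, write $a \preceq b$ if $a \oplus 1_n \precsim b \oplus 1_n$ for some $n$. This is a preorder that respects direct sums. We write $m \cdot a$ for the direct sum of $m$ copies of $a$. We first show that for every contraction $v \in M_n(\tilde E)$ and $0 < \delta < 1$,
\begin{equation}\label{eq:defects}
(1 - vv^* - \delta)_+ \preceq (1 - v^*v - \delta)_+ \preceq (1 - vv^* - \delta)_+.
\end{equation}
Put $w = v\,g(v^*v)$, where $g(t) = \max\{t, 1-\delta\}^{-1/2}$. Then $a \coloneqq 1 - w^*w$ and $a' \coloneqq 1 - ww^*$ are the elements $(1 - v^*v - \delta)_+$ and $(1 - vv^* - \delta)_+$ divided by $1 - \delta$. The matrix
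\[
U = \begin{pmatrix} w & a'^{1/2} \\ -a^{1/2} & w^* \end{pmatrix}
\quad\text{ is unitary, and }\quad
U\begin{pmatrix} 1 & 0 \\ 0 & a'^{1/2} \end{pmatrix}
= \begin{pmatrix} 1 & 0 \\ 0 & a^{1/2} \end{pmatrix}\begin{pmatrix} w & a' \\ -1 & w^* \end{pmatrix}.
\]
So $1_n \oplus a' \precsim 1_n \oplus a$, and \eqref{eq:defects} follows by symmetry.

For nonzero $u \in J_+$, let $S_u$ be the set of positive matrices $b$ over $J$ such that $b \preceq m \cdot u$ for some $m$. We claim that
\begin{equation}\label{eq:unit}
(b - \delta)_+ \in S_u \quad\text{ for every positive matrix $b$ over $J$ and every $\delta > 0$.}
\end{equation}
The set $S_u$ is closed under direct sums and is hereditary for $\precsim$. So $\{x \in J : x^*x \in S_u\}$ is a nonzero algebraic ideal of $E$. Let $L$ be its closure. A positive matrix $b$ over $J$ has entries in $L$ if and only if $(b - \delta)_+ \in S_u$ for all $\delta > 0$. Suppose that a contraction $v \in M_n(\tilde E)$ is an isometry modulo $L$. As $E/J$ is stably finite, $1 - vv^* \in M_n(J)$. Then~\eqref{eq:defects} shows that $1 - vv^* \in M_n(L)$. So $E/L$ is stably finite, and minimality gives $L = J$. This proves~\eqref{eq:unit}.

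Now fix a nonzero $u$ of the form $(b - \eta)_+$ with $b \in J_+$ and $\eta > 0$. We claim that $(m+1) \cdot u \not\preceq m \cdot u$ for every $m \ge 1$. Otherwise, for some $m$ we have $l \cdot u \preceq m \cdot u$ for all $l$. Choose $0 < \delta < 1$ with $u' \coloneqq (u - \delta)_+ \neq 0$. By~\eqref{eq:unit} for $u'$, we have $u \preceq j \cdot u'$ for some $j$. So $(mj+1) \cdot u \preceq mj \cdot u'$. For large $n$, the element $c = (mj \cdot u) \oplus 1_n$ therefore satisfies $u \oplus c \precsim (c - \delta)_+$. In particular, $c$ is compact in the Cuntz semigroup. Since $\tilde E$ is stably finite, $c \sim p$ for a projection $p$ \cite[Theorem~3.5]{BC}. But then $u \oplus p \precsim p$, so $p$ is infinite \cite[Lemma~3.1]{KR}. This contradiction proves the claim.

By the Goodearl--Handelman theorem, in the form of \cite[Proposition~2.1]{OPR}, there is a map $d : S_u \to [0,\infty)$ that is additive and $\preceq$-increasing and has $d(u) = 1$. By~\eqref{eq:unit}, the formula $b \mapsto \sup_{\delta > 0} d((b - \delta)_+)$ makes sense for all positive matrices over $J$, and it defines a lower semicontinuous dimension function. This is the dimension function $d_\tau$ of a lower semicontinuous $2$-quasitrace $\tau$ on $J$ \cite[Section~4]{ERS}, and $\tau$ is a trace because $J$ is exact \cite{Haa, BlKi}. It is densely defined because $d$ is finite. If $b \in J_+$ and $(b - \delta)_+ \neq 0$, then $u \preceq j \cdot (b - \delta)_+$ for some $j$ by~\eqref{eq:unit}, and so $d_\tau(b) \ge 1/j$. Hence $\tau$ is faithful.

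Finally, let $v \in M_n(\tilde E)$ be a contraction that is unitary modulo $J$. By~\eqref{eq:defects},
\[
d_\tau((1 - v^*v - t)_+) = d_\tau((1 - vv^* - t)_+) \qquad\text{ for } 0 < t < 1.
\]
Take $\delta = \frac12$ and let $w$, $a$, $a'$ and $U$ be as in the first paragraph. Integrating over $t \in (\frac12,1)$ gives $\tau(a) = \tau(a')$. We have $\partial[v] = [U(1_n \oplus 0)U^*] - [1_n \oplus 0]$. The difference of these two projections has entries in the Pedersen ideal, and its diagonal blocks are $-a'$ and $a$. So $\tau_*(\partial[v]) = 0$.
\end{proof}

\begin{proposition}\label{prop:gap}
Assume~\eqref{U}. Let $I \subsetneq J$ be ideals of $A$ with stably finite quotients, and suppose that no ideal strictly between them has a stably finite quotient. If $J$ is good, then so is $I$.
\end{proposition}
\begin{proof}
Let $\tau$ be the trace on $J/I$ that Proposition~\ref{prop:gaptrace} provides for $E = A/I$. Extend it to the product trace on $J' = (J/I) \otimes \Qq \otimes \Kk$. Let $h \in J/I$ be strictly positive, and choose nonzero projections $r_n \in \Qq$ so small that
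\[
b = \sum_{n \ge 1} 2^{-n}(h - 1/n)_+ \otimes r_n \otimes e_{nn}
\]
has $d_\tau(b) < 1$. Then $J_0 = \overline{bJ'b}$ is full in $J'$, and $\tau|_{J_0}$ extends to a faithful trace on $\tilde J_0$. By \cite{Br}, an isometry in $\Mm(J' \otimes \Kk)$ implements an isomorphism $J' \otimes \Kk \cong J_0 \otimes \Kk$, which therefore preserves traces. Applying Corollary~\ref{cor:tracial} to $\tilde J_0$, we obtain a trace-preserving embedding $\iota : J/I \to D_0 \otimes \Kk$, where $D_0 = \Qq_G$ for some $G$. Since $\tr_*$ is injective on $K_0(D_0)$ and $\tau_* \circ \partial = 0$, we have $\iota_* \circ \partial = 0$.

The algebra $J/I$ acts nondegenerately by compact operators on the Hilbert module $X = \overline{\iota(J/I)\ell^2(D_0)}$, and the action extends to $A/I$. By Kasparov's stabilisation theorem, $X \oplus \ell^2(D_0) \cong \ell^2(D_0)$. Acting by zero on the second summand, we get a homomorphism $\rho : A/I \to \Mm(D_0 \otimes \Kk)$. Its restriction to $J/I$ is an embedding in $D_0 \otimes \Kk$ with the same $KK$-class as $\iota$. So $\rho$ determines an extension of $A/J$ by $D_0 \otimes \Kk$ whose index map is $\iota_* \circ \partial = 0$. The exponential map vanishes because $K_1(D_0) = 0$. By Lemma~\ref{lem:coeff}, this extension has class zero. For an ample representation $\pi$ of $A/J$, Theorem~\ref{thm:absorb}(2) gives a unitary conjugate $\phi$ of $\rho \oplus \pi$ that agrees with $\pi$ modulo $D_0 \otimes \Kk$. Now Lemma~\ref{lem:transfer} applies.
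\end{proof}

\subsection{Step 2}

Near a limit point of the chain we use the second alternative in Lemma~\ref{lem:transfer}. This needs some preparation: we must control representations, then $K$-theory, and then combine the two.

\begin{lemma}\label{lem:close}
Let $I_n \subseteq J_n$ be ideals of $A$. Suppose either that $J_n = J$ is constant and the $I_n$ increase to a dense subset of $J$, or that $I_n = I$ is constant and the $J_n$ decrease to $I$. Then the following holds for large $n$. For each ample representation $\pi$ of $A/I_n$, there is an ample representation $\pi'$ of $A/J_n$ on the same space with $\|\pi(a) - \pi'(a)\| < \eps/3$ for all $a \in F$.
\end{lemma}
\begin{proof}
Choose a finite self-adjoint set $\mathcal U$ of unitaries in $\tilde A$ whose span contains $F$, and let $\delta > 0$. We claim that for large $n$ there is a unital completely positive (ucp) map $\chi : \tilde A/J_n \to \tilde A/I_n$ with $\|\chi(u + J_n) - (u + I_n)\| < \delta$ for $u \in \mathcal U$. In the first case, take a ucp lifting $\tilde A/J \to \tilde A$, which exists by the Choi--Effros theorem, and follow it by the quotient map. In the second case, nuclearity gives ucp maps $\theta : \tilde A/I \to M_k$ and $\eta : M_k \to \tilde A/I$ whose composite is within $\delta$ of the identity on $\mathcal U$. The states of $M_k(\tilde A/I)$ that vanish on some $M_k(J_n/I)$ form a convex set that determines the norm of each positive element, so they are weak$^*$ dense. Hence $\theta$ is a pointwise limit of completely positive maps that each vanish on some $J_n/I$, and we can normalise these to be unital. The claim follows.

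Extend $\pi$ unitally, and write $\pi \circ \chi = V^*\rho(\cdot)V$ for an isometry $V$ and a unital representation $\rho$ of $\tilde A/J_n$ on a separable space. Then $\|\rho(u)V - V\pi(u)\|^2 \le 2\delta$ for $u \in \mathcal U$. So on $\mathcal U$, the representation $\rho$ is within $2\sqrt{2\delta}$ of $\pi \oplus \rho'$, where $\rho'$ is the compression of $\rho$ by $1 - VV^*$. The maps $(\pi \oplus \rho')^\infty$ and $\pi \oplus (\pi \oplus \rho')^\infty$ are unitarily equivalent. So on $\mathcal U$, a unitary conjugate of $\rho^\infty$ is within $4\sqrt{2\delta}$ of $\pi \oplus \rho^\infty$. Add an ample representation of $A/J_n$ to both. The first sum is an ample representation of $A/J_n$. The second is an ample representation of $A/I_n$, so it is approximately unitarily equivalent to $\pi$. Taking $\delta$ small gives the result.
\end{proof}

\begin{lemma}\label{lem:cells}
Assume~\eqref{U}. Let $E$ be separable and nuclear, and let $V_0$ be a graded subspace of $K_*(E) \otimes \Q$ that does not contain the class of any nonzero projection over $E$. Then there is an embedding $\iota$ of $E$ in a stably finite rational UCT algebra such that $\iota_*(V_0) = 0$.
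\end{lemma}
\begin{proof}
Choose a rational UCT algebra $A'$ with $K_*(A') = (K_*(E) \otimes \Q)/V_0$. By Lemma~\ref{lem:coeff}, the natural map $K_*(E) \to K_*(A')$ is induced by some $\alpha \in KK(E,A')$. Lemma~\ref{lem:realise} gives an algebra $D$ that is $KK$-equivalent to $A'$ and contains $E \otimes \Kk$ as an ideal, such that the inclusion represents $\alpha$ and the quotient is a suspension. Lemma~\ref{lem:sf}(2) shows that $D$ is stably finite.
\end{proof}

\begin{lemma}\label{lem:small}
Assume~\eqref{U}. For $n \ge 1$, let $I_0 \subseteq I_n \subseteq J_n$ be ideals of $A$ with $J_n$ good, and let $\iota_n : A/I_n \to D_n$ be an embedding in a stably finite rational UCT algebra. Let $V = K_*(A/I_0) \otimes \Q$, let $V_n$ be the kernel of $V \to K_*(A/J_n) \otimes \Q$, and let $\pi_0$ be an ample representation of $A/I_0$. Suppose that
\begin{enumerate}
\item for each finite-dimensional graded subspace $W$ of $V$, the map $(\iota_n)_* : V \to K_*(D_n)$ vanishes on $W \cap V_n$ for large $n$; and
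\item for large $n$ there is an ample representation $\pi_n$ of $A/J_n$ with $\|\pi_n(a) - \pi_0(a)\| < \eps/3$ for all $a \in F$.
\end{enumerate}
Then $I_n$ is good for large $n$.
\end{lemma}
\begin{proof}
We may assume that (2) holds for every $n$. Since $V$ is countable, (1) gives an increasing sequence of finite-dimensional graded subspaces $W_n$ with union $V$ such that $(\iota_n)_*$ vanishes on $W_n \cap V_n$ for every $n$. So some graded linear map $K_*(A/J_n) \otimes \Q \to K_*(D_n)$ agrees with $-(\iota_n)_*$ on $W_n$. By Lemma~\ref{lem:coeff} and Theorem~\ref{thm:absorb}(1), it is induced by a class $[\psi_n,\pi_n] \in KK(A/J_n,D_n)$. Put $\alpha_n = \iota_n \oplus \psi_n$ and $\pi_n' = 0 \oplus \pi_n$. The class
\[
x_n = [\alpha_n,\pi_n'] \in KK(A/I_0,D_n)
\]
annihilates $W_n$.

Each element of $K_*(A/I_0)$ is thus annihilated by all but finitely many $x_n$. So the $x_n$ together define a homomorphism into $K_*(\bigoplus_n D_n)$. By Lemma~\ref{lem:coeff} and Theorem~\ref{thm:absorb}(1) again, it is induced by a class $[\sigma,\pi_0] \in KK(A/I_0,\bigoplus_n D_n)$. Let $\sigma_n$ be the coordinates of $\sigma$. Since $\sigma - \pi_0$ takes values in the $c_0$-direct sum,
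\[
\|\sigma_n(a) - \pi_0(a)\| \to 0 \qquad\text{ for all } a \in A.
\]
Also $[\sigma_n,\pi_0] = x_n$ by Lemma~\ref{lem:coeff}, because these classes agree on $K$-theory.

Take $n$ so large that $\sigma_n$ is within $\eps/6$ of $\pi_0$ on $F$. We have $[\alpha_n \oplus \pi_0, \pi_n' \oplus \sigma_n] = 0$. So Theorem~\ref{thm:absorb}(3) gives a unitary $u \in 1 + D_n \otimes \Kk$ such that
\[
\|u(\alpha_n \oplus \pi_0 \oplus \pi_0^\infty)(a)u^* - (\pi_n' \oplus \sigma_n \oplus \pi_0^\infty)(a)\| < \eps/6 \qquad\text{ for all } a \in F.
\]
Let $\phi = \Ad u \circ (\alpha_n \oplus \pi_n \oplus \pi_n^\infty)$ and $\pi = \pi_n' \oplus \pi_n \oplus \pi_n^\infty$. Then $\pi$ is an ample representation of $A/J_n$, and $\phi$ agrees with it modulo $D_n \otimes \Kk$. On $F$ they differ by less than $\eps/3 + \eps/6 + \eps/6 + \eps/3 = \eps$. On $J_n$ the map $\phi$ is unitarily equivalent to $\iota_n \oplus 0$, so $J_n \cap \ker\phi = I_n$. By Lemma~\ref{lem:transfer}, $I_n$ is good.
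\end{proof}

\begin{proposition}\label{prop:limits}
Assume~\eqref{U}.
\begin{enumerate}
\item The intersection of a decreasing sequence of good ideals is good.
\item Let $(I_n)$ be an increasing sequence of ideals of $A$ with stably finite quotients. If $J = \overline{\bigcup_n I_n}$ is good, then $I_n$ is good for large $n$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) Let $(J_n)$ be the sequence and $I$ its intersection. We apply Lemma~\ref{lem:small} with $I_0 = I_n = I$. The subspaces $V_n$ decrease; let $V_\infty$ be their intersection. If $p$ is a projection over $A/I$ with $[p] \in V_\infty$, then $p$ vanishes in every $A/J_n$ by Lemma~\ref{lem:sf}(1), and so $p = 0$. Hence Lemma~\ref{lem:cells} gives an embedding $\iota$ of $A/I$ that annihilates $V_\infty$. Take $\iota_n = \iota$. For finite-dimensional $W$ we have $W \cap V_n = W \cap V_\infty$ for large $n$, which gives the first hypothesis of Lemma~\ref{lem:small}. Lemma~\ref{lem:close} gives the second.

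(2) By Lemma~\ref{lem:close}, after discarding finitely many terms and calling the first remaining one $I_0$, the second hypothesis of Lemma~\ref{lem:small} holds with $J_n = J$. Let $\iota_n$ be the embedding of $A/I_n$ that Lemma~\ref{lem:cells} gives for $V_0 = 0$. The space $W \cap V_n$ is finite dimensional and does not depend on $n$. By continuity of $K$-theory, its image in $K_*(A/I_n) \otimes \Q$ is zero for large $n$. This gives the first hypothesis.
\end{proof}

\subsection{Step 3 and proof of Theorem\texorpdfstring{~\ref{thm:UtoE}}{ 4.1}}

\begin{proof}[Proof of Theorem~\ref{thm:UtoE}]
By Lemma~\ref{lem:sf}(1), the ideals of $A$ with stably finite quotient are closed under intersections and under closures of directed unions. Let $\mathcal C$ be a maximal chain of such ideals. By maximality, $\mathcal C$ contains $0$ and $A$, and it contains the intersection and the closed union of each of its nonempty subsets. Since $A$ is separable, each such intersection or closed union is that of a monotone sequence in the subset.

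Let $J$ be the intersection of all the good members of $\mathcal C$. Then $J$ is good by Proposition~\ref{prop:limits}(1). Suppose that $J \neq 0$, and let $I$ be the closed union of the members of $\mathcal C$ that are strictly contained in $J$. If $I = J$, then one of those members is good by Proposition~\ref{prop:limits}(2). If $I \neq J$, then by maximality no ideal strictly between $I$ and $J$ has a stably finite quotient, so $I$ is good by Proposition~\ref{prop:gap}. Both conclusions contradict the definition of $J$. So $0$ is good.

Thus every separable, nuclear, stably finite $C^*$-algebra embeds in another one, in which a given finite set is as close as we like to a finite-dimensional subalgebra. Repeating this gives a sequence $A = A_1 \subseteq A_2 \subseteq \cdots$ of such algebras, with dense sequences $(a_{m,j})_j$ in $A_m$, such that $\{a_{m,j} : m,j \le n\}$ is within $1/n$ of a finite-dimensional subalgebra of $A_{n+1}$. By Bratteli's local characterisation, $\varinjlim A_n$ is AF.
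\end{proof}

\section{Stably finite extensions}\label{sec:ext}

We now construct stably finite extensions whose AF embeddings carry information about other $C^*$-algebras. The first two constructions deal with the two coefficient algebras in~\eqref{U}.

\begin{proposition}\label{prop:EtoQ}
Assume~\eqref{E}. Then $c_0 \otimes \Qq$ is a UCT coefficient algebra.
\end{proposition}
\begin{proof}
Let $D = \Qq_G$ with $G$ infinite dimensional, so that $D$ is $KK$-equivalent to $c_0 \otimes \Qq$. Let $N$ be acyclic, and represent $x \in KK(N,D) \cong KK^1(SN,D)$ by an extension
\[
0 \to D \otimes \Kk \xrightarrow{\ i\ } E \to SN \to 0.
\]
The map $i$ induces an isomorphism in $K$-theory, so $E$ is stably finite by Lemma~\ref{lem:sf}(2). By~\eqref{E} there is an embedding $j$ of $E$ in an AF algebra $C$, and we may assume that $C \cong C \otimes \Qq$. As $G$ is totally ordered, every nonzero element of $K_0(D)$ is, up to sign, the class of a nonzero projection. So $(j \circ i)_* : K_0(D) \to K_0(C)$ is an injection of rational vector spaces, and has a left inverse. By the UCT for AF algebras, $j \circ i$ has a left inverse in $KK$. Hence so does $i$. But $i_*x = 0$ by exactness, so $x = 0$.
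\end{proof}

\begin{proposition}\label{prop:EtoR}
Assume~\eqref{E}. Then $\Rr$ is a UCT coefficient algebra.
\end{proposition}
\begin{proof}
Let $N$ be acyclic. By Proposition~\ref{prop:R}(1), it suffices to show that each $x \in KK(N,M)$ has image zero in $KK(N,\Rr)$. By Theorem~\ref{thm:kirch}, $q_*x$ is the class of an embedding $\theta : N \to M/B$. Let $E = q^{-1}(\theta(N)) + \C 1$, a unital separable nuclear subalgebra of $M$. Proposition~\ref{prop:EtoQ} and Lemma~\ref{lem:coeff} show that $B$ is a UCT coefficient algebra. So $q$ induces isomorphisms $KK(N,E) \cong KK(N,E/B)$ and $KK(N,M) \cong KK(N,M/B)$. Since $\theta$ takes values in $E/B$, it follows that $x$ is the image of some $y \in KK(N,E)$.

Apply Corollary~\ref{cor:unique} to $E$ and $\tr|_E$. The resulting algebra has a faithful trace, so it is stably finite. By~\eqref{E} it embeds unitally in an AF algebra $C \cong C \otimes \Qq$. This gives a unital embedding $\psi : E \to C$ along which every trace on $C$ pulls back to $\tr|_E$. Choose a trace on $C$, and a unital homomorphism $\eta : C \to \Rr$ that induces it. By Proposition~\ref{prop:R}(2), $\eta \circ \psi$ has the same class as the inclusion $E \subseteq \Rr$. So the image of $x$ in $KK(N,\Rr)$ is $\eta_*\psi_*y$. But $C$ is a rational UCT algebra, so $\psi_*y \in KK(N,C) = 0$.
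\end{proof}

AF-embeddability does not pass to quotients in general. The third construction shows that it does for extensions that are purely large in the sense of Elliott and Kucerovsky \cite{EK}, and that we are free to choose such an extension to be $KK$-contractible.

\begin{proposition}\label{prop:contractible}
For each separable $C^*$-algebra $A$ there is a semisplit extension $0 \to SA \otimes \Kk \to E \to A \to 0$ with the following properties.
\begin{enumerate}
\item The algebra $E$ is $KK$-equivalent to $0$.
\item If $A$ is nuclear, exact, stably finite or quasidiagonal, then $E$ has the same property.
\item If $E$ is AF-embeddable, then so is $A$.
\end{enumerate}
\end{proposition}
\begin{proof}
Choose an ample representation $\pi$ of $A$ on $H$ and a rank-one projection $e$ on $H$ with $e\pi(A) = 0$. Put $I = SA \otimes \Kk(H)$ and
\[
E = \{f \otimes e + 1 \otimes \pi(f(1)) : f \in CA\} + I \subseteq \widetilde{CA} \otimes (\Kk(H) + \pi(A)).
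\]
This extension is the sum of a split extension and the stabilisation of $0 \to SA \to CA \to A \to 0$. So it is semisplit and its class in $KK^1(A,SA)$ is invertible, which gives~(1).

Nuclearity passes to extensions. Stable finiteness passes to $E$ by Lemma~\ref{lem:sf}(2), as there are no nonzero projections over $I$. If $A$ is exact or quasidiagonal, then so are $\widetilde{CA}$, $\Kk(H) + \pi(A)$ and their tensor product \cite[Chapters 7 and~10]{BO}, and hence so is $E$. This proves~(2).

For~(3), we first show that $b \precsim y$ in $E$ whenever $b \in I_+$ and $y \in E_+ \setminus I$. Let $a \neq 0$ be the image of $y$ in $A$, so that $k = y - 1 \otimes \pi(a)$ belongs to $CA \otimes \Kk(H)$. The spectral projection of $\pi(a)$ for $[\|a\|/2,\|a\|]$ has infinite rank. So it dominates the mutually orthogonal ranges of a sequence of isometries $s_n$. We have $\|(1 \otimes s_n)^*k\| \to 0$, and hence $(1 \otimes s_n)^*y(1 \otimes s_n) \ge \|a\|/4$ for large $n$. The element $r = (1 \otimes s_n)b^{1/2}$ of $I$ then satisfies $r^*yr \ge (\|a\|/4)b$, so $b \precsim y$.

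Now suppose that $E$ is contained in an AF algebra $C$, and let $L$ be the ideal of $C$ generated by $I$. It suffices to show that $L \cap E = I$, for then $A$ embeds in $C/L$. If not, there are $x \in (L \cap E)_+$ and $\delta > 0$ with $y = (x - \delta)_+ \notin I$. As $L$ is AF, $y \precsim p$ for some nonzero projection $p \in L$. Since $I$ generates $L$, the projection $p \oplus p$ is Cuntz subequivalent to a finite direct sum of elements of $I_+$. Since $I$ is stable, $p \oplus p \precsim b$ for a single $b \in I_+$. So $p \oplus p \precsim b \precsim y \precsim p$, which is impossible in an AF algebra.
\end{proof}

We can now assemble our main result.

\begin{theorem}\label{thm:main}
The following statements are equivalent.
\begin{enumerate}
\item Every separable, nuclear, stably finite $C^*$-algebra embeds in an AF algebra.
\item Every separable, nuclear, stably finite $C^*$-algebra that satisfies the UCT embeds in an AF algebra.
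\item For every separable nuclear $C^*$-algebra $A$, both of the natural maps
\[
KK(A, c_0 \otimes \Qq) \to \Hom\Big(K_0(A), \bigoplus_{\N}\Q\Big)
\quad\text{ and }\quad
KK(A,\Rr) \to \Hom(K_0(A),\R)
\]
are isomorphisms.
\end{enumerate}
\end{theorem}
\begin{proof}
Clearly (1) implies~(2). A $C^*$-algebra that is $KK$-equivalent to $0$ satisfies the UCT, so Proposition~\ref{prop:contractible} shows that (2) implies~(1). Propositions \ref{prop:EtoQ} and~\ref{prop:EtoR}, together with Lemma~\ref{lem:coeff}, show that (1) implies~(3). The converse is Theorem~\ref{thm:UtoE}.
\end{proof}

Proposition~\ref{prop:contractible} also applies directly to the AF-embedding problem for exact $C^*$-algebras \cite[Problem~VIII]{STW}.

\begin{corollary}\label{cor:exact}
If every separable, exact, quasidiagonal $C^*$-algebra that is $KK$-equivalent to $0$ is AF-embeddable, then every separable, exact, quasidiagonal $C^*$-algebra is AF-embeddable.
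\end{corollary}

We finish with two consequences of~\eqref{E} that mention neither finiteness nor $KK$-theory. A nuclear $C^*$-algebra violating either of them would disprove~\eqref{E}.

\begin{corollary}\label{cor:Ktheory}
Assume~\eqref{E}, and let $A$ be any separable nuclear $C^*$-algebra.
\begin{enumerate}
\item For every separable $A'$, the product $K_*(A) \otimes K_*(A') \to K_*(A \otimes A')$ is rationally injective.
\item Let $X$ be a finite-dimensional self-adjoint subspace of $A$. The classes of all projections $p \in M_n(A)$ with $n \ge 1$ and $\dist(p,M_n(X)) < 1/4$ span a finite-dimensional subspace of $K_0(A) \otimes \Q$.
\end{enumerate}
\end{corollary}
\begin{proof}
(1) Choose a rational UCT algebra $C$ and a class $\gamma \in KK(C, A \otimes \Qq)$ that induces an isomorphism in $K$-theory. By Theorem~\ref{thm:main} and Lemma~\ref{lem:coeff}, $\gamma$ has a left inverse. So $K_*(C \otimes A') \to K_*(A \otimes \Qq \otimes A')$ is injective, and the K\"unneth formula for $C$ gives the result.

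(2) Otherwise there are such projections $p_k \in M_{n_k}(A)$, $k \ge 1$, with linearly independent classes. By Theorem~\ref{thm:main}, there exists $x \in KK(A,\Rr)$ with $x_*[p_k] = kn_k$ for all $k$. Choose self-adjoint $a_k \in M_{n_k}(X)$ with $\|a_k - p_k\| < 1/4$. Since $X$ is finite dimensional, $(a_k)_k$ belongs to $A \otimes P$ for a separable unital subalgebra $P$ of $\prod_k M_{n_k}$. Its spectrum misses $1/2$, so it has a spectral projection $p \in A \otimes P$ whose $k$th coordinate is equivalent to $p_k$. Write $(x \otimes \operatorname{id}_P)_*[p]$ as a difference of classes of projections in $M_m(\Rr \otimes P)$. Taking $k$th coordinates gives $kn_k \le mn_k$ for every $k$, a contradiction.
\end{proof}

\section{Examples}\label{sec:examples}

Our first example illustrates Step~1 of Section~\ref{sec:UtoE}. The second shows what can go wrong with the coefficient algebra $\Rr$ in the absence of nuclearity.

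\subsection{}
Let $s$ be the unilateral shift, and let $E = C^*(s \oplus s^*)$. There is an extension
\[
0 \to \Kk \oplus \Kk \to E \to C(\T) \to 0
\]
whose index map has range $\Z(1,-1)$. So $E$ is stably finite by Lemma~\ref{lem:sf}(2). It has no faithful trace because it contains $\Kk$. The quotient of $E$ by either copy of $\Kk$ is the Toeplitz algebra, which is infinite. So $J = \Kk \oplus \Kk$ satisfies the hypothesis of Proposition~\ref{prop:gaptrace} although it is not simple. It has many faithful densely defined traces, but only the multiples of $\Tr \oplus \Tr$ annihilate the range of the index map. This is why we work with maximal chains of ideals with stably finite quotients, and why the trace on each gap has to be chosen with care. The $2$-graph in \cite[Section~6.2]{aHNS} likewise has a stably finite $C^*$-algebra with an infinite quotient.

\subsection{}
Let $\Gamma = \operatorname{SL}_3(\Z)$, and let $p$ be the Kazhdan projection in the full group algebra $C^*(\Gamma)$. Choose a self-adjoint $f \in \C\Gamma$ with $\|f - p\| < 1/4$, and let $X$ be the span of the support of $f$. For an irreducible unitary representation $\sigma$ of finite dimension $n$, the homomorphism determined by $g \mapsto g \otimes \sigma(g)$ carries $p$ to a projection $p_\sigma$ within $1/4$ of $M_n(X)$. By Schur's lemma, the conjugate of an irreducible finite-dimensional representation $\sigma'$ sends $p_\sigma$ to a rank-one projection if $\sigma' \cong \sigma$, and to zero otherwise. There are infinitely many inequivalent $\sigma$, so the classes $[p_\sigma]$ span an infinite-dimensional space. The proof of Corollary~\ref{cor:Ktheory}(2) then shows that
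\[
KK(C^*(\Gamma),\Rr) \to \Hom(K_0(C^*(\Gamma)),\R)
\]
is not surjective. Any proof of~\eqref{E}, even one restricted to the UCT class, rules out this behaviour for every separable nuclear $C^*$-algebra.

\end{document}
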